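# Rootwise bounds for spherical functions on symmetric spaces of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the bound that stationary phase predicts for spherical functions on symmetric spaces of compact, noncompact and Euclidean type. The constant is uniform as the spectral and spatial variables approach any walls. The compact case proves a conjecture of Y. Zhang. In the noncompact case the bound is global and holds for all complex spectral parameters. The results extend to Heckman–Opdam functions with arbitrary positive multiplicities. For the Dunkl kernel we also prove the matching lower bound. The proofs use the parabolic first-order systems that Langen employed for the Dunkl kernel with a fixed regular spectral parameter.

## 1. Introduction

Let $\mathfrak a$ be a Euclidean space of dimension $n$, and write $\alpha(x)=\langle\alpha,x\rangle$. Consider a symmetric space $G/K$ of noncompact type with restricted roots $\Sigma\subset\mathfrak a$, multiplicities $m_\alpha$ and Weyl group $W$. Let $\varphi_\lambda$ be its spherical functions, tempered for $\lambda\in\mathfrak a$, and let $\psi_\mu$ be those of the compact dual. Stationary phase predicts that

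$$|\psi_\mu(\exp ix)|\le C\sum_{w\in W}\prod_{\alpha\in\Sigma_+}\big(1+|\alpha(w\mu)\sin\alpha(x)|\big)^{-m_\alpha/2}\tag{1.1}$$

for all $\mu$ and $x$, and that

$$|\varphi_\lambda(\exp x)|\le C\sum_{w\in W}\prod_{\alpha\in\Sigma_+}\big(1+|\alpha(w\lambda)\,\alpha(x)|\big)^{-m_\alpha/2}\tag{1.2}$$

for all $\lambda\in\mathfrak a$ and bounded $x$. Inequality (1.1) is Zhang's conjecture [Z]. The difficulty is that the critical sets of the phase degenerate when both variables approach walls.

### Previous results

**Compact type.** For $\mu$ in a closed cone of regular elements, (1.1) was proved by Clerc [C2] for $x$ in a compact regular set, and by Marshall [M] for $x$ near $0$. Zhang [Z] proved it in full for the group $\mathrm{SU}(3)$. Li and Zhang [LZ] obtained rootwise estimates for Weyl alternants. These treat characters of compact groups and spherical functions of complex groups, where $m\equiv2$ and there is an explicit formula.

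**Noncompact type.** Duistermaat, Kolk and Varadarajan [DKV] proved (1.2) for $x$ in a compact equisingular set. Marshall [M] proved it for $\lambda$ in a closed cone of regular elements, and Lutsko [Lu] bounded the constant in Marshall's theorem by $Ce^{A|x|}$. Li [Li] treated $\mathrm{SL}(3,\mathbb R)$. Blomer and Pohl [BP] gave a uniform bound with weaker decay.

The best global result is due to Brumley, Marshall, Matz and Peterson [BMMP, Theorem 2.4]. For $x$ in the closed positive chamber, $|\operatorname{Im}\lambda|$ small, and some $a>0$,

$$|\varphi_\lambda(\exp x)|\le C(1+|\lambda|)^a\max_w e^{-\langle\rho+w\operatorname{Im}\lambda,x\rangle}\sum_w\prod_{\alpha>0\text{ indivisible}}\Big(1+\min\big(\alpha(x),|\alpha(w\lambda)|^{-1}\big)\Big).\tag{1.3}$$

For complex $G$ they deduce a global form of (1.2) [BMMP, Theorem 2.5].

**Euclidean type.** For fixed regular $\lambda$, the expected bound is due to Clerc [C1] for Cartan motion groups and to Langen [La] for the Dunkl kernel. Chang, Li, Wen and Wu [CLWW] give bounds across the spectral walls after multiplying the kernel by a weight that vanishes on them.

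### New results

In Theorems 1 and 2, $R$ is a crystallographic root system spanning $\mathfrak a$, possibly non-reduced, and $k>0$ is a $W$-invariant function on $R$. Put $\rho=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$, and let $F_\lambda$ be the Heckman–Opdam hypergeometric function, with $F_\lambda(0)=1$. For $R=2\Sigma$ and $k_{2\alpha}=m_\alpha/2$ one has [HS, Part I, Ch. 5]

$$\varphi_\lambda(\exp x)=F_{i\lambda}(x),\qquad \psi_\mu(\exp ix)=F_{\mu+\rho}(ix).$$

The constants in the three theorems depend only on $(R,k)$.

**Theorem 1.** *For every dominant weight $\mu$ and every $x\in\mathfrak a$,*

$$|F_{\mu+\rho}(ix)|\le C\max_{w\in W}\prod_{\alpha\in R_+}\Big(1+\big|\alpha(w\mu)\sin\tfrac{\alpha(x)}2\big|\Big)^{-k_\alpha}.$$

*In particular, (1.1) holds on every symmetric space of compact type.*

Let $R_+^0$ be the set of indivisible positive roots, and put $k_\beta=0$ for $\beta\notin R$. Define

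$$h_\alpha(t,s)=\frac{1+\min(t,1/s)}{(1+s\min(t,1))^{k_\alpha+k_{2\alpha}}},\qquad \mathcal M(x,\lambda)=\max_{w\in W}\prod_{\alpha\in R_+^0}h_\alpha\big(\alpha(x),|\alpha(w\lambda)|\big).$$

**Theorem 2.** *For every $\lambda\in\mathfrak a_{\mathbb C}$ and every $x\in\overline{\mathfrak a_+}$,*

$$|F_\lambda(x)|\le C\,\mathcal M(x,\lambda)\,\max_{w\in W}e^{\langle w\operatorname{Re}\lambda-\rho,x\rangle}.$$

This gives (1.2) for every $G$. It replaces the loss $(1+|\lambda|)^a$ in (1.3) by the predicted decay, and it removes the restriction on $\operatorname{Im}\lambda$. For complex groups $h_\alpha(t,s)\asymp(1+t)/(1+ts)$, so it contains [BMMP, Theorem 2.5].

In Theorem 3, $R$ is the root system of any finite reflection group, $k\ge0$, and $E$ is the Dunkl kernel. Put

$$\mathcal A(x,\lambda)=\Big(\sum_{w\in W}|E(x,iw\lambda)|^2\Big)^{1/2},\qquad M(x,\lambda)=\max_{w\in W}\prod_{\alpha\in R_+}\big(1+|\alpha(x)\alpha(w\lambda)|\big)^{-k_\alpha}.$$

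**Theorem 3.** *For all $x,\lambda\in\mathfrak a$,*

$$C^{-1}M(x,\lambda)\le\mathcal A(x,\lambda)\le C\,M(x,\lambda).$$

The spherical functions of Cartan motion groups are the averages $|W|^{-1}\sum_wE(x,iw\lambda)$ for suitable $k$ [dJ2], so they are $O(M)$. Spherical functions oscillate, and we claim no lower bound in Theorems 1 and 2.

### Method

The key idea of [La], which builds on [RdJ] and [C1], is that the $|W|$ translates of a nonsymmetric eigenfunction satisfy an explicit first-order system adapted to each parabolic subgroup. Langen integrates this system along singular rays. That step divides by $\alpha(w\lambda)$, so it requires regular $\lambda$.

We use the same system in all directions at once. Near any point, it is the eigenvalue system for the rational Dunkl operators of the stabilizer, perturbed by a smooth matrix independent of $\lambda$. Its solutions are therefore concentrated near $W\lambda$ for the Dunkl transform of the stabilizer. This reduces pointwise bounds to local $L^2$ bounds and to Theorem 3 for the stabilizer. The passage to the stabilizer is an analytic counterpart of the parabolic restriction of [BE]. For large $x$ we then integrate along a singular ray, as in [La] and in Harish-Chandra's theory of the constant term.

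## 2. Background

We write $(wf)(x)=f(w^{-1}x)$. A prime marks objects attached to a root subsystem $R'\subset R$, with $R'_+=R'\cap R_+$ and the restricted multiplicity. The constants $c,C,N>0$, and those implicit in $\lesssim$ and $\asymp$, are independent of the variables $x,\lambda,\mu$.

### 2.1. Dunkl theory

Here $R$ need not be reduced or spanning. Proportional roots can be merged by adding their multiplicities. Put

$$D_\xi=\partial_\xi+\sum_{\alpha\in R_+}k_\alpha\frac{\alpha(\xi)}{\alpha(x)}(1-s_\alpha),$$

$$\omega(x)=\prod_{\alpha\in R_+}|\alpha(x)|^{2k_\alpha},\qquad \Omega(x)=\prod_{\alpha\in R_+}(1+|\alpha(x)|)^{2k_\alpha},\qquad\gamma=\sum_{\alpha\in R_+}k_\alpha.$$

We use the following facts from [dJ1].

**(D1)** One has $wD_\xi w^{-1}=D_{w\xi}$. The kernel $E$ is entire, and $D_\xi E(\cdot,z)=\langle\xi,z\rangle E(\cdot,z)$, $E(0,z)=1$. It satisfies $E(x,z)=E(z,x)=E(wx,wz)$ and $E(tx,z)=E(x,tz)$. For real $x$, $|E(x,z)|\le|W|^{1/2}e^{|x||\operatorname{Re}z|}$. It is the product of the Dunkl kernel on $\operatorname{span}R$ and the ordinary exponential on $R^\perp$.

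**(D2)** For a suitable $c_k>0$, the Dunkl transform $\hat f(\nu)=c_k\int f(x)\overline{E(x,i\nu)}\,\omega(x)\,dx$ is unitary on $L^2(\omega)$ and commutes with $W$. For $f\in C_c^\infty(\mathfrak a)$, $\hat f$ is a Schwartz function, $\widehat{D_\xi f}(\nu)=i\langle\xi,\nu\rangle\hat f(\nu)$, and

$$f(x)=c_k\int\hat f(\nu)E(x,i\nu)\,\omega(\nu)\,d\nu.$$

The inequality $(1+|a+b|)^{\pm1}\le(1+|a|)^{\pm1}(1+|b|)$ gives

$$\Omega(\lambda+\zeta)^{\pm1}\lesssim(1+|\zeta|)^{2\gamma}\Omega(\lambda)^{\pm1},\qquad M(x,\lambda+\zeta)\lesssim(1+|x||\zeta|)^\gamma M(x,\lambda).\tag{2.1}$$

### 2.2. Heckman–Opdam theory

Now let $(R,k)$ be as in Theorems 1 and 2. The Cherednik operators are

$$T_\xi=\partial_\xi+\frac12\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\coth\frac{\alpha(x)}2\,(1-s_\alpha)-\frac12\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)s_\alpha .$$

The sum of the first two terms is $W$-equivariant. Hence, if $T_\xi u=\langle\Lambda,\xi\rangle u$ for all $\xi$, the functions $u_w=wu$ satisfy the Knizhnik–Zamolodchikov system

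$$\partial_\xi u_w+\frac12\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\coth\frac{\alpha(x)}2\,(u_w-u_{s_\alpha w})=\langle w\Lambda,\xi\rangle u_w+\frac12\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\operatorname{sgn}(w^{-1}\alpha)\,u_{s_\alpha w}.\tag{2.2}$$

Put $\delta(x)=\prod_{\alpha\in R_+}|2\sinh\frac{\alpha(x)}2|^{2k_\alpha}$ and

$$\mathbf c(\lambda)=\mathrm{const}\prod_{\alpha\in R_+}\frac{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2})}{\Gamma(\langle\lambda,\alpha^\vee\rangle+\frac12k_{\alpha/2}+k_\alpha)},\qquad\mathbf c(\rho)=1.$$

For real $\lambda$, $|\mathbf c(i\lambda)|$ is $W$-invariant, and Stirling's formula gives

$$|\mathbf c(i\lambda)|\asymp\prod_{\alpha\in R_+^0}\big(1+|\alpha(\lambda)|^{-1}\big)\big(1+|\alpha(\lambda)|\big)^{-k_\alpha-k_{2\alpha}}.\tag{2.3}$$

We use four published facts.

**(H1)** [O, Theorem 3.15, Proposition 6.1]. There is a unique analytic function $G_\lambda$ on $\mathfrak a$ with $T_\xi G_\lambda=\langle\lambda,\xi\rangle G_\lambda$ and $G_\lambda(0)=1$. It is entire in $\lambda$, and

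$$F_\lambda=|W|^{-1}\sum_w wG_\lambda,\qquad |G_\lambda(x)|\le|W|^{1/2}\max_we^{\langle w\operatorname{Re}\lambda,x\rangle}.$$

**(H2)** (Plancherel formula [O, §9].) For $f\in C_c^\infty(\mathfrak a)$,

$$\int|f|^2\delta\,dx=\mathrm{const}\int_{\mathfrak a_+}\sum_{w\in W}\Big|\int f\;\overline{wG_{i\lambda}}\;\delta\,dx\Big|^2\frac{d\lambda}{|\mathbf c(i\lambda)|^2}.$$

The integrand is $W$-invariant in $\lambda$, so $\mathfrak a_+$ may be replaced by $\mathfrak a$. To see this, let $\alpha$ be simple, $s=s_\alpha$, $b=k_\alpha+2k_{2\alpha}$ and $z=\langle i\lambda,\alpha^\vee\rangle$. The relation $T_\xi s=sT_{s\xi}-b\,\alpha(\xi)$ and uniqueness give $G_{is\lambda}=(z\,sG_{i\lambda}+b\,G_{i\lambda})/(z+b)$. Since $z$ is imaginary, this changes the vector $(wG_{i\lambda})_w$ by a unitary matrix.

**(H3)** (Harish-Chandra series [HS, Part I, Ch. 4].) For regular $\lambda\in i\mathfrak a$ and $x\in\mathfrak a_+$,

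$$F_\lambda(x)=\sum_{w\in W}\mathbf c(w\lambda)\,e^{\langle w\lambda-\rho,x\rangle}\sum_{q\in\mathbb Z_{\ge0}R_+}\Gamma_q(w\lambda)e^{-\langle q,x\rangle}.$$

The series converges absolutely. Here $\Gamma_0=1$, $\Gamma_q=0$ for $q\notin\mathbb Z_{\ge0}R_+$, and

$$\langle q,q-2\lambda\rangle\Gamma_q(\lambda)=2\sum_{\alpha\in R_+}k_\alpha\sum_{j\ge1}\langle q-j\alpha+\rho-\lambda,\alpha\rangle\Gamma_{q-j\alpha}(\lambda).$$

**(H4)** (Jacobi polynomials [O, §2], [HS, Part I, Ch. 4].) Let $\mathbb T=\mathfrak a/2\pi\mathbb ZR^\vee$. Equip the span of the exponentials $e^\nu$, where $\nu$ is a weight, with the norm

$$\|u\|^2=\int_{\mathbb T}|u(ix)|^2\prod_{\alpha\in R_+}\big|\sin\tfrac{\alpha(x)}2\big|^{2k_\alpha}dx.$$

The nonsymmetric Jacobi polynomial $p_\mu$ is $e^\mu$ minus its orthogonal projection onto the span of certain lower exponentials. In particular $\|p_\mu\|\le\|1\|$. It satisfies $T_\xi p_\mu=\langle\tilde\mu,\xi\rangle p_\mu$, where $\tilde\mu=\mu+\frac12\sum_{\alpha\in R_+}\pm k_\alpha\alpha$ for suitable signs. For dominant $\mu$ with stabilizer $W_\mu$,

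$$F_{\mu+\rho}=\frac{\mathbf c(\mu+\rho)}{|W_\mu|}\sum_{w\in W}wp_\mu .$$

## 3. From $L^2$ bounds to pointwise bounds

**Lemma 4 (frequency localization).** *Let $(R,k)$ be as in §2.1. Let $\mathcal O\subset\mathfrak a$ be bounded, open and $W$-invariant, and let $Y\subset\mathcal O$ be compact. Suppose that $f_1,\dots,f_J\in C^\infty(\mathcal O)$ and $\mu_1,\dots,\mu_J\in\mathfrak a$ satisfy*

$$(D_\xi-i\langle\mu_j,\xi\rangle)f_j=\sum_lb_{\xi jl}f_l$$

*for $\xi$ in an orthonormal basis. Assume that the $b_{\xi jl}$ are smooth and bounded, with all derivatives bounded. Put $\|f\|^2=\sum_j\int_{\mathcal O}|f_j|^2\omega$. Then for every $N$ and every $y\in Y$,*

$$|f_j(y)|^2\le C\|f\|^2\max_l\ \Omega(\mu_l)\int_{\mathfrak a}\frac{\mathcal A(y,\mu_l+\zeta)^2}{(1+|\zeta|)^N}\,d\zeta .$$

*The constant depends only on $R,k,\mathcal O,Y,J,N$ and on bounds for finitely many derivatives of the $b_{\xi jl}$. It does not depend on the $\mu_l$.*

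*Proof.* Let $d(\nu)$ be the distance from $\nu$ to $\bigcup_lW\mu_l$. This function is $W$-invariant. Fix a $W$-invariant compact neighbourhood $Y_1\subset\mathcal O$ of $Y$. We claim that for all integers $m\ge0$, all $j$, and all smooth $\chi$ supported in $Y_1$,

$$\big\|(1+d)^m\,\widehat{\chi f_j}\big\|_{L^2(\omega)}\le C_m\|\chi\|_{C^m}\|f\|.\tag{3.1}$$

For $m=0$ this is Plancherel's theorem. Assume it for $m$. The function $\chi_\alpha=(\chi-s_\alpha\chi)/\alpha$ is smooth, $s_\alpha$-invariant and supported in $Y_1$, and $\|\chi_\alpha\|_{C^m}\lesssim\|\chi\|_{C^{m+1}}$. The product rule gives

$$(D_\xi-i\langle\mu_j,\xi\rangle)(\chi f_j)=\sum_l\chi b_{\xi jl}f_l+(\partial_\xi\chi)f_j+\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\,s_\alpha(\chi_\alpha f_j).$$

Since $d$ is invariant, the inductive hypothesis applies to every term on the right. The transform of the left side is $i\langle\nu-\mu_j,\xi\rangle\widehat{\chi f_j}(\nu)$. As $d(\nu)\le\sum_\xi|\langle\nu-\mu_j,\xi\rangle|$, we obtain (3.1) for $m+1$.

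Now take $\chi=1$ on $Y$. Inversion, Cauchy–Schwarz and (3.1) give

$$|f_j(y)|^2\lesssim\|f\|^2\int(1+d(\nu))^{-2m}\mathcal A(y,\nu)^2\,\omega(\nu)\,d\nu .$$

Bound $(1+d(\nu))^{-2m}$ by $\sum_{w,l}(1+|\nu-w\mu_l|)^{-2m}$, and substitute $\nu=w(\mu_l+\zeta)$ in each term. Both $\mathcal A(y,\cdot)$ and $\omega$ are $W$-invariant, and $\omega(\mu_l+\zeta)\lesssim\Omega(\mu_l)(1+|\zeta|)^{2\gamma}$. Taking $2m\ge N+2\gamma$ finishes the proof. ∎

For a root subsystem $R'\subset R$, define

$$\Pi(y,\lambda)=\max_{w\in W}\prod_{\alpha\in R_+\setminus R'}\big(1+|\alpha(w\lambda)|\big)^{-k_\alpha}\prod_{\alpha\in R'_+}\big(1+|\alpha(y)\alpha(w\lambda)|\big)^{-k_\alpha}.$$

Because $\Omega$ is $W$-invariant and $\Omega'$ is $W'$-invariant,

$$\max_{w\in W}\ \Omega'(w\lambda)M'(y,w\lambda)^2=\Omega(\lambda)\,\Pi(y,\lambda)^2.\tag{3.2}$$

**Proposition 5 (descent).** *Assume that $\mathcal A'\lesssim M'$. Let $\lambda\in\mathfrak a$, and let $f_w$ $(w\in W)$ be smooth functions on the ball $B(0,2\varepsilon)$ with*

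$$(D'_\xi-i\langle w\lambda,\xi\rangle)f_w=\sum_{v\in W}b_{\xi wv}f_v,\tag{3.3}$$

*where the coefficients are as in Lemma 4. Then for $|y|\le\varepsilon$,*

$$|f_w(y)|\le C\,\Omega(\lambda)^{1/2}\,\|f\|_{L^2(B(0,2\varepsilon),\,\omega')}\ \Pi(y,\lambda).$$

*The constant depends only on $R,R',k,\varepsilon$ and on bounds for finitely many derivatives of the coefficients.*

*Proof.* Apply Lemma 4 to $R'$ with $\mu_w=w\lambda$ and $N=2\gamma+n+1$. By the hypothesis and (2.1), the integral there is $\lesssim M'(y,w\lambda)^2$. Now use (3.2). ∎

The $L^2$ bounds will come from a weighted form of the classical inequalities of Bernstein and Plancherel–Pólya.

**Lemma 6.** *Let $r\ge1$. Let $g$ be entire on $\mathfrak a_{\mathbb C}$, with $|g(z)|\le C_ge^{r|\operatorname{Im}z|}$ for some $C_g$. Let $h>0$ be continuous on $\mathfrak a$, with*

$$h(\lambda+\zeta)\le A(1+r|\zeta|)^Ah(\lambda)\qquad(\lambda,\zeta\in\mathfrak a).$$

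*There are $c_0,C>0$, depending only on $A$, $R$ and $n$, such that the set $Z_r=\{\lambda\in\mathfrak a:|\alpha(\lambda)|\ge c_0/r\text{ for all }\alpha\in R\}$ satisfies*

$$\sup_{\mathfrak a}\frac{|g|}h\le C\sup_{Z_r}\frac{|g|}h,\qquad\qquad\sup_{\mathfrak a}\frac{|g|^2}{h^2}\le Cr^n\int_{Z_r}\frac{|g|^2}{h^2}\,d\lambda .$$

*Proof.* The function $g$ is bounded on $\mathfrak a$. Replacing $h$ by $h+\tau$ and letting $\tau\downarrow0$, we may assume that $S=\sup|g|/h$ is finite.

By the Paley–Wiener theorem, the Euclidean Fourier transform of $g$ is supported in the closed ball of radius $r$. Hence $g=g*r^n\phi(r\,\cdot)$ for a fixed Schwartz function $\phi$. It follows that $|\nabla g|\le CrSh$.

Choose $\lambda_0$ with $|g(\lambda_0)|\ge Sh(\lambda_0)/2$. On $B(\lambda_0,1/r)$ we have $h\asymp h(\lambda_0)$. So there is $c_1>0$ such that $|g|\ge c_1Sh$ on $B(\lambda_0,c_1/r)$. If $c_0$ is small, the slabs $|\alpha(\lambda)|<c_0/r$ cover at most half the volume of this ball. Both inequalities follow. ∎

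**Lemma 7.** *In the settings of §2.1 and §2.2 respectively, for all $r\ge1$ and $\lambda\in\mathfrak a$,*

$$\int_{|x|<r}|E(x,i\lambda)|^2\omega(x)\,dx\lesssim\frac{r^N}{\Omega(\lambda)},\qquad\int_{|x|<r}|G_{i\lambda}(x)|^2\delta(x)\,dx\lesssim\frac{r^N}{\Omega(\lambda)}.$$

*Proof.* Let $f\in C_c^\infty(B(0,r))$ and $g(\lambda)=\int\bar f\,G_{i\lambda}\,\delta\,dx$. By (H1) and (2.1), Lemma 6 applies with $h=\Omega^{-1/2}$. By (2.3), $\Omega(\nu)\lesssim r^{2|R_+|}|\mathbf c(i\nu)|^{-2}$ on $Z_r$. Using (H2), we get

$$|g(\lambda)|^2\Omega(\lambda)\lesssim r^N\int_{\mathfrak a}|g(\nu)|^2|\mathbf c(i\nu)|^{-2}d\nu\lesssim r^N\|f\|^2_{L^2(\delta)}.$$

Duality gives the second inequality. The first follows in the same way from (D1), (D2) and the bound $\Omega\lesssim r^{2\gamma}\omega$ on $Z_r$. ∎

Finally, we need a uniform way to choose the point at which to descend.

**Lemma 8.** *Let $R$ span $\mathfrak a$, and let $L\ge1$. There is a finite set $\mathcal E\subset[1,\infty)$ with the following property. For every $x\in\overline{\mathfrak a_+}$ there are $x_0\in\overline{\mathfrak a_+}$ and $\varepsilon\in\mathcal E$ such that $B(x,L)\subset B(x_0,\varepsilon)$, and every positive root either vanishes at $x_0$ or is at least $1$ on $B(x_0,2\varepsilon)$.*

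*Proof.* Let $\alpha_1,\dots,\alpha_n$ be the simple roots, let $\varpi_1,\dots,\varpi_n$ be the dual basis, and let $Q>1$. One of the intervals $(Q^j,Q^{j+1}]$, $0\le j\le n$, contains none of the numbers $\alpha_i(x)$. Put

$$x_0=\sum_{i:\ \alpha_i(x)>Q^{j+1}}\alpha_i(x)\varpi_i,\qquad\varepsilon=\Big(L+\sum_i|\varpi_i|\Big)Q^j.$$

Then $B(x,L)\subset B(x_0,\varepsilon)$. A positive root that does not vanish at $x_0$ has $\alpha(x_0)\ge cQ^{j+1}$. This exceeds $1+2\varepsilon|\alpha|$ once $Q$ is large in terms of $R$ and $L$. ∎

## 4. The upper bound in Theorem 3

We use induction on $|R|$. For $R=\emptyset$ we have $\mathcal A=M=1$. By (D1) we may assume that $R$ spans $\mathfrak a$ and, by homogeneity, that $|x|=1$. By compactness it suffices to treat $x$ near a fixed unit vector $x_0$, uniformly in $\lambda$.

Let $R'=\{\alpha\in R:\alpha(x_0)=0\}$, a proper subsystem. Choose $\varepsilon\le\frac12$ so that no root outside $R'$ vanishes on $\overline{B(x_0,2\varepsilon)}$. Then

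$$\omega(x_0+y)\asymp\omega'(y),\qquad M(x_0+y,\lambda)\asymp\Pi(y,\lambda)\qquad(|y|\le2\varepsilon).\tag{4.1}$$

Put $f_w(y)=E(x_0+y,iw\lambda)$. Since $E(s_\alpha x,iw\lambda)=E(x,is_\alpha w\lambda)$, the eigenvalue equation reads

$$(D'_\xi-i\langle w\lambda,\xi\rangle)f_w=-\sum_{\alpha\in R_+\setminus R'}k_\alpha\frac{\alpha(\xi)}{\alpha(x_0+y)}\,(f_w-f_{s_\alpha w}).$$

For $\xi\perp R'$ this is Langen's system, up to a gauge factor. It has the form (3.3), with coefficients independent of $\lambda$.

By Lemma 7 and (4.1), $\|f\|_{L^2(B(0,2\varepsilon),\omega')}\lesssim\Omega(\lambda)^{-1/2}$. The inductive hypothesis allows us to apply Proposition 5, which gives

$$|f_w(y)|\lesssim\Pi(y,\lambda)\asymp M(x_0+y,\lambda)\qquad(|y|\le\varepsilon).\qquad∎$$

From now on, Proposition 5 is available for every $R'\subset R$, including $R'=R$.

## 5. Proof of Theorem 1

Both sides are functions on the compact torus $\mathbb T$. It therefore suffices to treat $x=x_0+y$ near a fixed point $x_0$. Let

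$$R'=\{\alpha\in R:\alpha(x_0)\in2\pi\mathbb Z\}.$$

This is a root subsystem because $R$ is crystallographic. Choose $\varepsilon$ so that, for $|y|\le2\varepsilon$, we have $|\alpha(y)|\le1$ for all roots and $\sin\frac{\alpha(x_0+y)}2\ne0$ for $\alpha\notin R'$.

Put $f_w(y)=(wp_\mu)(i(x_0+y))$. Continuing (2.2) analytically to imaginary arguments gives

$$\partial_\xi f_w+\frac12\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\cot\frac{\alpha(x_0+y)}2\,(f_w-f_{s_\alpha w})=i\langle w\tilde\mu,\xi\rangle f_w+\frac i2\sum_{\alpha\in R_+}k_\alpha\alpha(\xi)\operatorname{sgn}(w^{-1}\alpha)f_{s_\alpha w}.$$

Let $\alpha\in R'$. Then $s_\alpha x_0-x_0\in2\pi\mathbb Z\alpha^\vee$, so periodicity gives $f_{s_\alpha w}(y)=f_w(s_\alpha y)$. Moreover,

$$\frac12\cot\frac{\alpha(x_0+y)}2-\frac1{\alpha(y)}$$

is smooth on $|y|\le2\varepsilon$. For $\alpha\notin R'$ the cotangent itself is smooth there. So the system has the form (3.3) with $\lambda=\tilde\mu$, and its coefficients are independent of $\mu$.

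On this ball, $\omega'(y)$ is comparable to the $W$-invariant weight in (H4) evaluated at $x_0+y$. Hence $\|f\|_{L^2(B(0,2\varepsilon),\omega')}\lesssim\|p_\mu\|\lesssim1$. Since $|\tilde\mu-\mu|\lesssim1$, Proposition 5 gives

$$|f_w(y)|\lesssim\Omega(\tilde\mu)^{1/2}\Pi(y,\tilde\mu)\asymp\Omega(\mu)^{1/2}\Pi(y,\mu)\qquad(|y|\le\varepsilon).$$

By Stirling's formula, $\mathbf c(\mu+\rho)\asymp\Omega(\mu)^{-1/2}$. So (H4) gives $|F_{\mu+\rho}(ix)|\lesssim\Pi(y,\mu)$.

Finally, $|\sin\frac{\alpha(x)}2|$ is at most $1$ for every root, and at most $|\alpha(y)|$ for $\alpha\in R'$. Hence $\Pi(y,\mu)$ is at most the maximum in Theorem 1. ∎

## 6. Proof of Theorem 2

In Steps 1–4, $\lambda$ is real, and we prove

$$|F_{i\lambda}(x)|\lesssim e^{-\rho(x)}\mathcal M(x,\lambda).\tag{6.1}$$

### Step 1. A bound with polynomial loss in $x$

Put

$$M_0(x,\lambda)=\max_w\prod_{\alpha\in R_+}\big(1+\min(1,\alpha(x))\,|\alpha(w\lambda)|\big)^{-k_\alpha},$$

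so that $M_0\lesssim\mathcal M$. We claim that

$$|(wG_{i\lambda})(x)|\lesssim(1+|x|)^Ne^{-\rho(x)}M_0(x,\lambda)\qquad(x\in\overline{\mathfrak a_+},\ w\in W).\tag{6.2}$$

Take $x_0$ and $\varepsilon$ from Lemma 8 with $L=1$. Let $R'=\{\alpha:\alpha(x_0)=0\}$ and $f_w(y)=(wG_{i\lambda})(x_0+y)$.

For $\alpha\in R'$ we have $f_{s_\alpha w}=s_\alpha f_w$, and $\frac12\coth\frac{\alpha(y)}2-\frac1{\alpha(y)}$ is smooth. For $\alpha\in R_+\setminus R'$ we have $\alpha(x_0+y)\ge1$ on $|y|<2\varepsilon$. Thus (2.2) has the form (3.3), and the bounds for the coefficients and their derivatives are independent of $x$ and $\lambda$. Only finitely many pairs $(R',\varepsilon)$ occur.

On $|y|<2\varepsilon$ we have $\delta(x_0+y)\asymp e^{2\rho(x)}\omega'(y)$. Lemma 7 therefore gives

$$\|f\|_{L^2(B(0,2\varepsilon),\omega')}\lesssim(1+|x|)^Ne^{-\rho(x)}\Omega(\lambda)^{-1/2}.$$

Since $\Pi(x-x_0,\lambda)\le M_0(x,\lambda)$, Proposition 5 proves (6.2). In particular, (6.1) holds for $|x|\le1$.

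### Step 2. Integration along a singular ray

We prove (6.1) by induction on the rank. For a subsystem $R'$ that does not span $\mathfrak a$, let $F'_\lambda$ be the product of the hypergeometric function on $\operatorname{span}R'$ and the exponential on its orthogonal complement. In rank zero, (6.1) is trivial.

By Step 1 and continuity, we may assume that $x\in\mathfrak a_+$ and $r=|x|\ge1$. Choose a simple root $\alpha_j$ with $\alpha_j(x)$ maximal. Put $H=\varpi_j$, and now let $R'=\{\alpha:\alpha(H)=0\}$. Then

$$\alpha(x+tH)\ge cr+t\qquad(\alpha\in R_+\setminus R',\ t\ge0).\tag{6.3}$$

Consider the vector

$$\Psi(t)=e^{\rho(x+tH)}\big((wG_{i\lambda})(x+tH)\big)_{w\in W}.$$

Use (2.2) with $\xi=H$, so that the roots of $R'$ drop out. Writing $\coth\frac a2=1+\frac2{e^a-1}$ and using (6.3), we obtain

$$\frac{d\Psi}{dt}=(X+V(t))\Psi,\qquad\|V(t)\|\lesssim e^{-cr-t},$$

where

$$(Xv)_w=i\langle w\lambda,H\rangle v_w+\sum_{\alpha>0,\ w^{-1}\alpha>0}k_\alpha\alpha(H)\,v_{s_\alpha w}.$$

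In this sum, $s_\alpha w$ is longer than $w$. So $X$ is an imaginary diagonal matrix plus a strictly triangular matrix that is independent of $\lambda$. The Duhamel expansion of $e^{tX}$ about the diagonal part therefore has at most $|W|$ terms. This gives $\|e^{tX}\|\lesssim(1+|t|)^{|W|}$ for all real $t$, uniformly in $\lambda$.

The function $M_0(x+tH,\lambda)$ is nonincreasing in $t$, so (6.2) gives $|\Psi(t)|\lesssim(r+t)^NM_0(x,\lambda)$. Hence

$$v=\Psi(0)+\int_0^\infty e^{-sX}V(s)\Psi(s)\,ds$$

is well defined. Since $e^{-cr}$ absorbs all powers of $r$,

$$|\Psi(t)-e^{tX}v|=\Big|\int_t^\infty e^{(t-s)X}V(s)\Psi(s)\,ds\Big|\lesssim e^{-t/2}M_0(x,\lambda).$$

Let $\theta(t)$ be the mean of the entries of $e^{tX}v$. It is an exponential polynomial with purely imaginary exponents, and

$$\big|e^{\rho(x+tH)}F_{i\lambda}(x+tH)-\theta(t)\big|\lesssim e^{-t/2}M_0(x,\lambda)\qquad(t\ge0).\tag{6.4}$$

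### Step 3. Identification of $\theta$

Let $\lambda$ be regular, and expand $e^{\rho(x+tH)}F_{i\lambda}(x+tH)$ by (H3). By dominated convergence, the terms with $\langle q,H\rangle>0$ contribute $o(1)$ as $t\to\infty$. No uniformity is needed here.

The remaining $q$ lie in $\mathbb Z_{\ge0}R'_+$. For these, the recursion involves only roots of $R'$. Since $\rho-\rho'\perp R'$, it gives $\Gamma_q=\Gamma'_q$.

The group $W'$ fixes $H$ and permutes $R_+\setminus R'$. In particular, $\mathbf d=\mathbf c/\mathbf c'$ is $W'$-invariant. Grouping the terms into cosets $W'w$ and using (H3) for $R'$, we get

$$e^{\rho(x+tH)}F_{i\lambda}(x+tH)=\sum_{w\in W'\backslash W}\mathbf d(iw\lambda)\,e^{it\langle w\lambda,H\rangle}\,e^{\rho'(x)}F'_{iw\lambda}(x)+o(1).$$

An exponential polynomial with purely imaginary exponents that tends to $0$ as $t\to+\infty$ vanishes identically. By (6.4), the sum on the right therefore equals $\theta(t)$. Taking $t=0$ in (6.4) gives the uniform estimate

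$$\Big|e^{\rho(x)}F_{i\lambda}(x)-\sum_{w\in W'\backslash W}\mathbf d(iw\lambda)\,e^{\rho'(x)}F'_{iw\lambda}(x)\Big|\lesssim M_0(x,\lambda).\tag{6.5}$$

### Step 4. Crossing the spectral walls

We apply Lemma 6 to $g(\lambda)=e^{\rho(x)}F_{i\lambda}(x)$ and $h=\mathcal M(x,\cdot)$. The growth condition on $g$ follows from (H1). Since $\min(t,1/s)\asymp t/(1+ts)$, we have

$$h_\alpha(t,s_1)\lesssim(1+t|s_1-s_2|)^{1+k_\alpha+k_{2\alpha}}\,h_\alpha(t,s_2).$$

As $\alpha(x)\lesssim r$, the condition on $h$ holds with $A$ independent of $x$. It therefore suffices to prove (6.1) for $\lambda\in Z_r$.

Let $\lambda\in Z_r$, $\nu\in W\lambda$ and $\alpha\in R_+^0\setminus R'$. By (6.3), $\alpha(x)|\alpha(\nu)|\gtrsim1$. Hence $\min(\alpha(x),|\alpha(\nu)|^{-1})\gtrsim|\alpha(\nu)|^{-1}$, and (2.3) gives

$$|\mathbf d(i\nu)|\lesssim\prod_{\alpha\in R_+^0\setminus R'}h_\alpha\big(\alpha(x),|\alpha(\nu)|\big).\tag{6.6}$$

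By the inductive hypothesis, for each $w$ there is $\nu\in W'w\lambda$ such that

$$e^{\rho'(x)}|F'_{iw\lambda}(x)|\lesssim\prod_{\alpha\in R_+^0\cap R'}h_\alpha\big(\alpha(x),|\alpha(\nu)|\big).$$

Since $\mathbf d(iw\lambda)=\mathbf d(i\nu)$, we may use (6.6) with this same $\nu$. Each term of the sum in (6.5) is therefore $\lesssim\mathcal M(x,\lambda)$, and so is the error. This proves (6.1).

### Step 5. Complex parameters

As in [RdJ] and [La], we use a Phragmén–Lindelöf argument. Let $\lambda=\eta+i\sigma$ with $\eta,\sigma\in\mathfrak a$, and put $b=\max_w\langle w\eta,x\rangle$. By (H1), the entire function

$$g(z)=e^{\rho(x)-bz}F_{z\eta+i\sigma}(x)$$

is bounded on $\operatorname{Re}z\ge0$. The Poisson inequality for $\log|g|$ and (6.1) give

$$\log|g(1)|\le C+\frac1\pi\int_{-\pi/2}^{\pi/2}\log\mathcal M(x,\sigma+\eta\tan\vartheta)\,d\vartheta .$$

The function $\log h_\alpha(t,s)$ is Lipschitz in $\log s$, uniformly in $t$. If $\alpha(\lambda)=0$, then $\alpha(\sigma+\eta\tan\vartheta)=0$ as well. Otherwise there is an angle $\vartheta_\alpha$ with

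$$\frac{|\alpha(\sigma+\eta\tan\vartheta)|}{|\alpha(\lambda)|}=\frac{|\cos(\vartheta-\vartheta_\alpha)|}{\cos\vartheta}.$$

Consequently,

$$\log\mathcal M(x,\sigma+\eta\tan\vartheta)\le\log\mathcal M(x,\lambda)+C\sum_{\alpha:\ \alpha(\lambda)\ne0}\Big|\log\frac{|\cos(\vartheta-\vartheta_\alpha)|}{\cos\vartheta}\Big|.$$

Each summand has mean at most $2\log2$ over $(-\pi/2,\pi/2)$. Hence $|g(1)|\lesssim\mathcal M(x,\lambda)$, which is Theorem 2. ∎

## 7. The lower bound in Theorem 3

We return to the setting of §2.1 and begin with a Harnack inequality.

**Lemma 9.** *Let $R$ span $\mathfrak a$, and let $L\ge1$. If $|x|\le1$ and $|\zeta|<L$, then $\mathcal A(x,\lambda+\zeta)\le C_L\,\mathcal A(x,\lambda)$.*

*Proof.* By $W$-invariance we may assume that $\lambda\in\overline{\mathfrak a_+}$. Lemma 8, applied to $\lambda$, provides a centre $z_0$ and a radius $\varepsilon$. It suffices to show that $\mathcal A(x,z_0+y)\asymp\mathcal A(x,z_0)$ for $|y|<\varepsilon$, with constants depending on $L$. By continuity we may take $y$ regular.

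Put $\phi(t)=(E(z_0+ty,iwx))_{w\in W}$. By (D1), $|\phi(t)|=\mathcal A(x,z_0+ty)$. On $0<t\le1$ the eigenvalue equation reads

$$\frac{d\phi}{dt}=-\frac1tS\phi+V(t)\phi,\qquad(S\phi)_w=\sum_{\alpha>0,\ \alpha(z_0)=0}k_\alpha(\phi_w-\phi_{s_\alpha w}),$$

with $\|V(t)\|\le C_L$. The matrix $S$ is positive semidefinite, and $S\phi(0)=0$. Therefore

$$\phi(t)-\phi(0)=\int_0^t(s/t)^S\,V(s)\phi(s)\,ds,\qquad\|(s/t)^S\|\le1.$$

Gronwall's inequality gives $|\phi(t)-\phi(0)|\le(e^{C_Lt}-1)|\phi(0)|$. Hence $|\phi(t_0)|\asymp|\phi(0)|$ for a small $t_0=t_0(L)>0$. On $[t_0,1]$ the coefficient matrix is bounded, so Gronwall's inequality in both directions gives $|\phi(1)|\asymp|\phi(t_0)|$. ∎

We now run the descent in reverse, again by induction on $|R|$. Make the reductions of §4, and take $x_0$, $R'$ and $\varepsilon$ as there. Shrink $\varepsilon$ so that the balls $B(z,2\varepsilon)$, $z\in Wx_0$, are disjoint, and let $\mathcal O$ be their union. Let $x=x_0+y$, with $|x|=1$ and $|y|\le\varepsilon$.

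Fix $\mu\in W\lambda$. Define $g\in C^\infty(\mathcal O)$ to be $E'(\,\cdot-x_0,i\mu)$ on $B(x_0,2\varepsilon)$ and $0$ on the other balls. On each ball $B(z,2\varepsilon)$, the function $g$ satisfies the eigenvalue equations with parameter $i\mu$ for the Dunkl operators of the roots vanishing at $z$. So on that ball,

$$(D_\xi-i\langle\mu,\xi\rangle)g=\sum_{\alpha>0,\ \alpha(z)\ne0}k_\alpha\frac{\alpha(\xi)}{\alpha(\cdot)}\,(g-s_\alpha g).$$

By equivariance, the family $(wg)_{w\in W}$ satisfies the hypotheses of Lemma 4 for the full system $R$, with frequencies $w\mu$. By (4.1) and Lemma 7 for $R'$, its squared $L^2(\omega)$ norm is $\lesssim\Omega'(\mu)^{-1}$. Lemma 4, with $N=2\gamma+n+1$, gives

$$\Omega'(\mu)\,|E'(y,i\mu)|^2\lesssim\Omega(\lambda)\int\frac{\mathcal A(x,\lambda+\zeta)^2}{(1+|\zeta|)^N}\,d\zeta .$$

Take the maximum over $\mu\in W\lambda$. The inductive hypothesis $\mathcal A'\gtrsim M'$, together with (3.2) and (4.1), yields

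$$M(x,\lambda)^2\le C\int\frac{\mathcal A(x,\lambda+\zeta)^2}{(1+|\zeta|)^N}\,d\zeta .$$

By the upper bound and (2.1), the region $|\zeta|\ge L$ contributes at most $C_1L^{-1}M(x,\lambda)^2$ to the right side. Fix $L\ge\max(1,2C_1)$ and absorb this term into the left side. By Lemma 9, the region $|\zeta|<L$ contributes $O(\mathcal A(x,\lambda)^2)$. Hence $M\lesssim\mathcal A$, and Theorem 3 is proved. ∎
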